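# Type isomorphism with sums is arithmetic equality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two simple types built from atoms, the unit type, sums, products and function types are isomorphic if and only if they define the same function on the positive integers. Type isomorphism with sums is therefore decidable, and every exponential identity of the positive integers holds in every bicartesian closed category. This answers a question left open by Fiore, Di Cosmo and Balat in 2002. We also decide type isomorphism, with sums, for Moggi's monadic metalanguage and for call-by-push-value.

## 1. Introduction

Azevedo de Amorim, Kura and Saville [5] treat three languages in one semantic framework: the simply typed λ-calculus, the monadic metalanguage, and call-by-push-value (CBPV). They use presheaf models to prove a conservativity theorem, but must omit sum types. One source for their gluing argument is Fiore, Di Cosmo and Balat [8], who were studying a more basic question about sums: *when are two types isomorphic?* We answer this question for all three languages.

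Until Section 7, a *type* is an expression

$$A,B ::= x_i \mid 1 \mid A+B \mid A\times B \mid B^A$$

in atoms $x_1,\dots,x_n$, where $n\ge1$. We write $A\cong B$ if there are λ-terms $A\to B$ and $B\to A$ that are mutually inverse modulo βη. Equivalently, $A$ and $B$ are isomorphic in every bicartesian closed category, under every interpretation of the atoms.

Reading $A$ as an arithmetic expression gives a function $|A|:(0,\infty)^n\to(0,\infty)$. Isomorphic types give the same function on positive integers, as one sees by interpreting them in finite sets.

### Previous results

Without sums, the converse holds and isomorphism is finitely axiomatised (Soloviev [18]; Bruce, Di Cosmo and Longo [6]).

With sums, the usual "high school" laws are already incomplete for arithmetic. Put $P=1+x$, $Q=1+x+x^2$, $R=1+x^3$ and $S=1+x^2+x^4$. Wilkie [19] showed that these laws do not prove the true identity

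$$(P^x+Q^x)^y\,(R^y+S^y)^x=(P^y+Q^y)^x\,(R^x+S^x)^y .$$

Its natural proof extracts the factor $1-x+x^2$, which is not a type. Gurevič [9] showed that no finite set of laws is complete.

Fiore, Di Cosmo and Balat [8] realised a family of Wilkie–Gurevič identities as isomorphisms, and deduced that isomorphism is not finitely axiomatisable. They left open whether all true identities are isomorphisms, and whether isomorphism is decidable. The main partial results are these.

- Ilik [11] settled both questions for a restricted class of types on which the high school laws are complete, and for atoms instantiated by fixed finite types.
- Asatryan [3] proved that all true identities hold for finite posets, provided each variable denotes a poset with an isolated point.
- Alsulami, Jackson and Kinyon [1] proved in 2026 that they hold in all multiplicatively idempotent models of the high school laws. This includes Heyting algebras, so arithmetically equal types are logically equivalent.

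Altenkirch [2] records as open the corresponding conjecture for dependent types, that finite sets are complete for definable isomorphism.

### New results

**Theorem A.** *For all types $A$ and $B$, we have $A\cong B$ if and only if $|A|$ and $|B|$ agree on all tuples of positive integers. Type isomorphism is decidable, and mutually inverse terms can be computed when they exist.*

In particular, every true identity in $1,+,\times$ and exponentiation holds for arbitrary posets, for small categories, and in every topos. Types also satisfy cancellation: each of $A+C\cong B+C$, $A\times C\cong B\times C$ and $A^C\cong B^C$ implies $A\cong B$.

The second theorem uses a continuation-passing translation $(-)^\circ$, defined in Section 7.

**Theorem B.**

1. *Two types of the monadic metalanguage with binary sums are isomorphic if and only if their translations agree on positive integers.*
2. *The same holds for CBPV with finite sums, including the empty type. In this case isomorphism has a finite axiomatisation.*

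*Both problems are decidable.*

Part 1 depends on Theorem A. Part 2 is much easier, and resembles known axiomatisations for control operators [12] and higher-order references [7].

Theorem A does not extend to pure function types into the empty type, as observed in [8]. For example, $0^x+0^{0^x}=1$ holds in the natural numbers but fails in some Heyting algebras. We do not settle decidability for that larger language.

### Method

Lovász [14] showed that finite structures are isomorphic when they receive equally many homomorphisms from every finite structure. This reduces isomorphism to equations between integers, where subtraction is available and $1-x+x^2$ causes no difficulty. His argument does not apply directly to λ-terms, because the hom-sets are infinite.

We therefore build a sequence of categories with finite hom-sets. As in a CBPV model, function arguments come from a separate category, and function types are powers by its objects. The category built at one stage supplies the arguments for the next. We show that arithmetically equal types have equal homomorphism counts (Sections 3 and 4), and that every morphism of these categories is λ-definable (Section 5).

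## 2. Cited results

We use four published results.

**Finite model property** (Scherer [17]). Two terms of the simply typed λ-calculus with finite sums and products are βη-equal if they have the same denotation under every assignment of finite sets to the atoms.

**Ax's theorem** ([4, Theorem 3], applied to real analytic functions). Let $u_1,\dots,u_N$ be real analytic on $(0,\infty)^n$ and $\mathbb Q$-linearly independent modulo constants. Then

$$\operatorname{trdeg}_{\mathbb R}\mathbb R(u_1,\dots,u_N,e^{u_1},\dots,e^{u_N})\ \ge\ N+\operatorname{rank}(\partial u_j/\partial x_i).$$

**Hardy's theorem** [10]. A function of one variable, built from real constants, arithmetic operations, $\exp$ and $\log$ and defined for large arguments, is eventually zero or eventually nonzero.

Hence, if $|A|$ and $|B|$ agree on positive integers, they agree on $(0,\infty)^n$: apply Hardy's theorem and analyticity to one variable at a time. We write $|A|=|B|$ for either condition.

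**Macintyre's theorem** [15]. It is decidable whether $|A|$ and $|B|$ agree on all positive integers.

## 3. Transferring identities to rings

### Generators

We use Wilkie's algebraically independent generators [19]. For completeness we derive their independence from Ax's theorem.

Put $G_0=\{x_1,\dots,x_n\}$. Suppose $G_k$ is a set of positive analytic functions on $(0,\infty)^n$ that is algebraically independent over $\mathbb R$. Then $\mathbb Z[G_k]$ is a polynomial ring.

A *base of stage $k$* is an irreducible element of $\mathbb Z[G_k]$ that is everywhere positive and does not belong to $G_k\setminus G_0$. Atoms and prime numbers are bases. A *pair of stage $k$* is a pair $(p,m)$, where $p$ is a base of stage $k$ and $m$ is a nonempty product of elements of $G_k$. Set

$$G_{k+1}=G_0\cup\{p^m : (p,m)\text{ is a pair of stage }k\}.$$

**Lemma 1 (Wilkie).** *For every $k$ we have $G_k\subseteq G_{k+1}$. The family consisting of the atoms and the functions $p^m$, indexed by the pairs of stage $k$, is algebraically independent over $\mathbb R$.*

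*Proof.* Assume the statement below $k$. Adjoining indeterminates preserves irreducibility, so bases and pairs of earlier stages are also of stage $k$. Hence $G_k\subseteq G_{k+1}$.

Let $P$ be a finite set of nonconstant bases and $Q$ a finite set of pairs. Call $(P,Q)$ *closed* if:

- $P$ contains the atoms and every nonconstant base of a pair in $Q$;
- every element of $P$, and every exponent of a pair in $Q$, is a polynomial in the atoms and the functions $p^m$ with $(p,m)\in Q$.

Any $(P,Q)$ can be enlarged to a closed one by repeatedly adding what is missing. The process stops because stages decrease.

Suppose $(P,Q)$ is closed and the functions

$$\log p\quad(p\in P),\qquad m\log p\quad((p,m)\in Q)\tag{1}$$

are $\mathbb Q$-linearly independent modulo constants. Their Jacobian has rank $n$, since they include the $\log x_i$. They and their exponentials lie in the field generated over $\mathbb R$ by the $n+\#P+\#Q$ functions

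$$x_i,\qquad \log p\quad(p\in P),\qquad p^m\quad((p,m)\in Q).\tag{2}$$

By Ax's theorem, the family (2) is algebraically independent. We use this observation twice.

First let $P$ have stage $k$ and let $Q$ have stage below $k$. An integer relation among the functions (1), modulo constants, makes a product of integer powers of the $p\in P$ and the $p^m$ constant. These are pairwise non-associate, nonconstant irreducibles of $\mathbb Z[G_k]$, so the relation is trivial. Therefore $G_k$, together with the logarithms of all nonconstant bases of stage $k$, is algebraically independent.

Now let both $P$ and $Q$ have stage $k$. The functions (1) are polynomials in the independent family just obtained. Those with $p$ nonconstant are distinct monomials containing a logarithm. For a prime number $p$, the function $m\log p$ is the nonconstant monomial $m$ with coefficient $\log p$. Logarithms of primes are $\mathbb Q$-linearly independent, so again there is no nontrivial relation. The independence of (2) completes the induction. ∎

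Let $G=\bigcup_kG_k$. Its elements are *generators*, and their finite products, including $1$, are *monomials*. By Lemma 1, a non-atomic generator is $p^m$ for a unique pair $(p,m)$.

Let $f\in\mathbb Z[G]$ be everywhere positive. Its irreducible factors have no zeros, so they can be chosen positive. Thus $f$ is a product of bases and non-atomic generators. Since $(p^l)^m=p^{lm}$, it follows that

$$f^m\text{ is a monomial for every monomial }m\ne1.\tag{3}$$

By induction on $A$, every $|A|$ is therefore a nonzero polynomial in $G$ with coefficients in $\mathbb N$.

### The transfer lemma

**Lemma 2.** *Let $S$ be a submonoid of the monomials and let $R$ be a commutative ring. Suppose $S$ acts on $R$ by maps $\tau_m$ that preserve $1$ and multiplication. Let $c_1,\dots,c_n\in R$.*

*Then there are a subring $E\subseteq\mathbb Z[G]$ containing the atoms and a ring homomorphism $\varphi:E\to R$ with $\varphi(x_i)=c_i$, such that for every positive $f\in E$ and every $m\in S$,*

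$$f^m\in E\qquad\text{and}\qquad\varphi(f^m)=\tau_m\varphi(f).$$

*Proof.* Let $H$ be the least subset of $G$ that contains the atoms and contains $p^m$ whenever $p\in\mathbb Z[H]$ is a base and $1\neq m\in S$. Put $E=\mathbb Z[H]$.

By Lemma 1, we may choose the images of the elements of $H$ freely. Define them by recursion on stage:

$$\varphi(x_i)=c_i,\qquad \varphi(p^m)=\tau_m\varphi(p).$$

The required property is trivial for $m=1$. It is also multiplicative in $f$, and the factors of an element of $E$ lie in $E$. So assume that $m\ne1$ and that $f$ is irreducible.

If $f$ is a base, the property holds by definition. Otherwise $f=p^l\in H$, with $p\in E$ and $l\in S$. Then $f^m=p^{lm}\in H$, and

$$\varphi(f^m)=\tau_{lm}\varphi(p)=\tau_m\varphi(f).\qquad∎$$

### Normal types

Call a type $X$ *monomial* if $|X|$ is a monomial. Call a type *normal* if, in each subexpression $B^X$, the exponent $X$ is monomial.

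**Lemma 3.** *Every type is isomorphic to a nonempty finite sum of normal monomial types. In particular, it is isomorphic to a normal type.*

*Proof.* First, $|X|=1$ implies $X\cong1$, by induction on $X$. Indeed, such an $X$ is neither an atom nor a sum. If it is a product, both factors have value $1$. If it is $B^A$, then $|B|=1$.

Now prove the lemma by induction on the type. Atoms, $1$ and sums are immediate, and products follow by distributivity. For $B^A$, we may assume that $B$ has the required form and that $A=\sum_jX_j$ with each $X_j$ normal and monomial. Then $B^A\cong\prod_jB^{X_j}$. If $|X_j|=1$, the corresponding factor is isomorphic to $B$. Otherwise it is a normal monomial type, by (3). Distribute once more. ∎

## 4. Finite tables and homomorphism counts

Let $\mathbf{Fin}$ be the category of finite sets. For $Z\in\mathbf{Fin}^n$, write $[\![-]\!]_Z$ for the set-theoretic interpretation of types and terms in which $x_i$ denotes $Z_i$.

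**Definition.** An *argument category* is a category $\mathcal C$ whose objects form a set of types, containing $1$ and closed under $\times$, with the following structure.

- **(C1)** Its hom-sets are finite and $1$ is terminal. Each $X\times X'$ is a product, with chosen projections that are epimorphisms.
- **(C2)** Each morphism $\sigma:X\to X'$ is assigned a term $t_\sigma:X\to X'$. For every $Z$, the assignments $X\mapsto[\![X]\!]_Z$ and $\sigma\mapsto[\![t_\sigma]\!]_Z$ form a functor. This functor sends the chosen projections to the set-theoretic projections.

Fix an argument category $\mathcal C$. The *$\mathcal C$-types* are generated by

$$A,B::=x_i\mid1\mid A+B\mid A\times B\mid A^X\qquad(X\in\mathcal C).$$

Let $\mathcal F$ be the category of covariant functors $\mathcal C\times\mathbf{Fin}^n\to\mathbf{Fin}$. For $Y\in\mathcal F$ and a morphism $u$ of $\mathcal C$, abbreviate $Y(u,\mathrm{id})$ to $Y(u)$.

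Each $\mathcal C$-type $A$ determines an object $F_A\in\mathcal F$. Interpret $1$, $+$ and $\times$ pointwise, and put

$$F_{x_i}(\Gamma,Z)=Z_i,\qquad F_{A^X}(\Gamma,Z)=F_A(\Gamma,Z)^{\mathcal C(\Gamma,X)}.$$

A morphism $(u,h):(\Delta,Z)\to(\Gamma,Z')$ acts on $F_{x_i}$ by $h_i$, and on $F_{A^X}$ by

$$(\omega_\rho)_{\rho:\Delta\to X}\ \longmapsto\ \big(F_A(u,h)(\omega_{\sigma u})\big)_{\sigma:\Gamma\to X}.$$

One should think of an element of $F_{A^X}(\Gamma,Z)$ as a finite table. It records the results of a function on the arguments that $\mathcal C$ can produce from one element of $\Gamma$.

We need two facts about $\mathcal F$.

**Components.** Write $\mathbf 1=(1,\dots,1)\in\mathbf{Fin}^n$. The object $(1,\mathbf1)$ is terminal in $\mathcal C\times\mathbf{Fin}^n$. Call $Y\in\mathcal F$ *connected* if $Y(1,\mathbf1)$ is a singleton. Sorting elements by their images in $Y(1,\mathbf1)$ expresses any $Y$ as a finite sum of connected subfunctors, its *components*. A map from a connected functor to a sum factors through exactly one summand.

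**Powers.** For $X\in\mathcal C$, define $(L_XY)(\Delta,Z)=Y(X\times\Delta,Z)$. There is a bijection

$$\mathcal F(Y,F_{A^X})\cong\mathcal F(L_XY,F_A),\qquad\beta\leftrightarrow\widetilde\beta,\tag{4}$$

given by

$$\beta(y)_\sigma=\widetilde\beta\big(Y(\langle\sigma,\mathrm{id}\rangle)\,y\big),\qquad \widetilde\beta(y')=F_A(\pi_2)\big(\beta(y')_{\pi_1}\big).\tag{5}$$

Here $y\in Y(\Delta,Z)$, $\sigma:\Delta\to X$ and $y'\in Y(X\times\Delta,Z)$. Each formula takes natural transformations to natural transformations. They are mutually inverse by naturality and the product equations

$$(X\times\pi_2)\langle\pi_1,\mathrm{id}\rangle=\mathrm{id},\qquad \pi_1\langle\sigma,\mathrm{id}\rangle=\sigma,\qquad\pi_2\langle\sigma,\mathrm{id}\rangle=\mathrm{id}.$$

**Lemma 4.** *The set $\mathcal F(Y,F_A)$ is finite for every $Y\in\mathcal F$ and every $\mathcal C$-type $A$.*

*Proof.* Use induction on $A$. Let $\alpha:Y\to F_{x_i}$, let $y\in Y(\Gamma,Z)$, and put $\mathbf2=(2,\dots,2)$. For every $h:Z\to\mathbf2$, naturality gives

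$$h_i(\alpha(y))=\alpha(Y(!,h)\,y).$$

The maps $h_i$ separate the points of $Z_i$. So $\alpha$ is determined by its value at the object $(1,\mathbf2)$, for which there are finitely many choices.

The unit and products are immediate. For sums, decompose $Y$ into components. For powers, use (4). ∎

The next lemma is Lovász's argument [14], arranged to work although the indexing category is infinite.

**Lemma 5.** *Let $F,F'\in\mathcal F$. If $\mathcal F(Y,F)$ and $\mathcal F(Y,F')$ are finite and of equal size for every $Y$, then $F\cong F'$.*

*Proof.* For each map $F\to F'$ that is not pointwise injective, choose two distinct elements of some $F(\Gamma,Z)$ that it identifies. Let $J$ be the finite set of chosen pairs. For $K\subseteq J$, let $F/K$ be the quotient of $F$ by the least congruence containing $K$. It belongs to $\mathcal F$.

For $W\in\{F,F'\}$, inclusion–exclusion shows that the number of maps $F\to W$ identifying no pair in $J$ is

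$$\sum_{K\subseteq J}(-1)^{\#K}\,\#\mathcal F(F/K,W).$$

This number is the same for both choices of $W$. It is positive for $W=F$, because of the identity map. Hence some map $F\to F'$ identifies no pair in $J$, and so is pointwise injective.

By symmetry there is also a pointwise injective map $F'\to F$. All values of $F$ and $F'$ are finite, so both maps are pointwise bijective. ∎

**Proposition 6.** *Suppose that every object of $\mathcal C$ is monomial, and that objects $X,X'$ with $|X|=|X'|$ are isomorphic in $\mathcal C$. Then, for $\mathcal C$-types $A$ and $B$,*

$$|A|=|B|\quad\Longrightarrow\quad F_A\cong F_B.$$

*Proof.* Let $\Omega$ be the set of isomorphism classes of connected objects of $\mathcal F$. Let $R=\mathbb Z^\Omega$, with pointwise ring operations. For $c\in R$ and arbitrary $Y\in\mathcal F$, let $\bar c(Y)$ be the product of the values of $c$ on the components of $Y$.

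For $X\in\mathcal C$, define $\tau_X:R\to R$ by

$$(\tau_Xc)(Y)=\bar c(L_XY)\qquad(Y\text{ connected}).$$

This map preserves $1$ and multiplication. Since $L_X$ preserves finite sums, we have $\overline{\tau_Xc}(Y)=\bar c(L_XY)$ for every $Y$. The isomorphisms $L_1\cong\mathrm{Id}$ and $L_{X'}L_X\cong L_{X\times X'}$ then give

$$\tau_1=\mathrm{id},\qquad\tau_X\tau_{X'}=\tau_{X\times X'}.$$

Moreover, $\tau_X$ depends only on the isomorphism class of $X$ in $\mathcal C$, and hence only on $|X|$. We have obtained an action on $R$ of the monoid $S=\{|X|:X\in\mathcal C\}$.

By Lemma 4, we may define $c_A\in R$ by $c_A(Y)=\#\mathcal F(Y,F_A)$ for connected $Y$. Then $\bar c_A(Y)=\#\mathcal F(Y,F_A)$ for all $Y$. Connectedness and (4) give the following equations in $R$:

$$c_1=1,\qquad c_{A+B}=c_A+c_B,\qquad c_{A\times B}=c_Ac_B,\qquad c_{A^X}=\tau_Xc_A.$$

Apply Lemma 2 with $\varphi(x_i)=c_{x_i}$. By induction on $A$, we have $|A|\in E$ and $\varphi(|A|)=c_A$. Thus $|A|=|B|$ implies $c_A=c_B$, and Lemma 5 applies. ∎

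## 5. Maps between tables are definable

In this section $\mathcal C$ is any argument category. All semantic assertions are made for every $Z$, which we omit from the notation. The terms we construct do not depend on $Z$. We write $\sigma\gamma$ for $[\![t_\sigma]\!](\gamma)$.

Let $A$ be a $\mathcal C$-type, and let $a\in[\![A]\!]$, $\Gamma\in\mathcal C$ and $\gamma\in[\![\Gamma]\!]$. Define the *table* $a|_\gamma\in F_A(\Gamma,Z)$ by recursion on $A$. At atoms and the unit, $a|_\gamma=a$. On pairs and injections the operation is componentwise. On functions,

$$f|_\gamma=\big(f(\sigma\gamma)|_\gamma\big)_{\sigma:\Gamma\to X}.$$

Induction on $A$ gives

$$F_A(u)(a|_\delta)=a|_{u\delta}\qquad(u:\Delta\to\Gamma,\ \delta\in[\![\Delta]\!]).\tag{6}$$

**Lemma 7.** *An element of $[\![A]\!]$ is determined by its tables.*

*Proof.* Use induction on $A$. The table at $\Gamma=1$ determines an element of an atom, and determines the injection used by an element of a sum. The unit and products are immediate. For a function $f$, an argument $\xi$ and any $\delta$, equation (6) gives

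$$f(\xi)|_\delta=F_A(\pi_2)\big((f|_{(\xi,\delta)})_{\pi_1}\big).$$

So the tables of $f$ determine those of $f(\xi)$, and hence $f(\xi)$ itself. ∎

**Proposition 8.** *For every $\alpha:F_A\to F_B$ there is a term $t_\alpha:A\to B$ such that*

$$([\![t_\alpha]\!]\,a)|_\delta=\alpha(a|_\delta)\tag{7}$$

*for all $a\in[\![A]\!]$, $\Delta\in\mathcal C$ and $\delta\in[\![\Delta]\!]$.*

The term will tabulate its input, and will extend the table whenever it passes under a λ. It must reuse earlier answers. Asking the same question twice would create case branches with inconsistent answers, in which a term of the required type need not exist.

*Proof.* **Step 1: shapes and records.** A *shape* of $A$ at $\Gamma$ is an element of the finite set $F_A(\Gamma,\mathbf1)$. The shape of an element of $F_A(\Gamma,Z)$ is its image under $Z\to\mathbf1$. For $u:\Delta\to\Gamma$, a shape $s'$ at $\Delta$ *lies over* a shape $s$ at $\Gamma$ if $F_A(u)s'=s$.

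For each shape $s$, define a record type $A[s]$:

$$x_i[*]=x_i,\qquad 1[*]=1,\qquad (A_1\times A_2)[(s_1,s_2)]=A_1[s_1]\times A_2[s_2],$$

$$(A_1+A_2)[\mathrm{in}_js]=A_j[s],\qquad (A^X)[(s_\sigma)_\sigma]=A^X\times\prod_{\sigma:\Gamma\to X}A[s_\sigma].$$

If $a|_\gamma$ has shape $s$, define the *record* $\mathrm{rec}_\gamma(a)\in[\![A[s]]\!]$ in the same way as $a|_\gamma$, except that injections are erased and each function is stored along with its results:

$$\mathrm{rec}_\gamma(f)=\big(f,\ (\mathrm{rec}_\gamma(f(\sigma\gamma)))_\sigma\big).$$

By induction on $A$, the elements of $F_A(\Gamma,Z)$ of shape $s$ form a set $\prod_jZ_j^{k_j}$, naturally in $Z$. There is one coordinate for each atomic field of $A[s]$. The coordinates of $a|_\gamma$ are the corresponding fields of $\mathrm{rec}_\gamma(a)$.

**Step 2: computing and extending records.** We construct terms with the following properties.

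(a) For each $\Gamma$, there is a term

$$\Gamma\times A\to\sum_sA[s]$$

that sends $(\gamma,a)$ to $\mathrm{in}_s\,\mathrm{rec}_\gamma(a)$, where $s$ is the shape of $a|_\gamma$.

(b) For each epimorphism $u:\Delta\to\Gamma$ and each shape $s$ at $\Gamma$, there is a term

$$\Delta\times A[s]\to\sum_{s'\text{ over }s}A[s'].$$

Whenever $a|_{u\delta}$ has shape $s$, this term sends $(\delta,\mathrm{rec}_{u\delta}(a))$ to $\mathrm{in}_{s'}\,\mathrm{rec}_\delta(a)$, where $s'$ is the shape of $a|_\delta$.

Both constructions are by induction on $A$. Atoms and the unit are trivial. For products, combine the two inductively given terms by distributivity. For sums, (a) performs a case analysis, and (b) uses the summand specified by $s$.

For (a) at $A^X$, apply (a) at $A$ to each of the finitely many $f(t_\sigma\gamma)$. Retain $f$, and distribute.

For (b) at $A^X$, the map $\sigma\mapsto\sigma u$ from $\mathcal C(\Gamma,X)$ to $\mathcal C(\Delta,X)$ is injective, because $u$ is an epimorphism. A shape $(s'_\rho)_\rho$ lies over $(s_\sigma)_\sigma$ exactly when $s'_{\sigma u}$ lies over $s_\sigma$ for every $\sigma$. Treat each $\rho:\Delta\to X$ as follows.

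- If $\rho=\sigma u$, the input contains a field of type $A[s_\sigma]$, holding $\mathrm{rec}_{u\delta}(f(\rho\delta))$. Apply (b) at $A$ to that field.
- Otherwise, use the stored function $f$ to form $f(t_\rho\delta)$, and apply (a) at $A$ and $\Delta$.

Retain $f$, and distribute. The resulting sum ranges exactly over the shapes that lie over $s$.

**Step 3: constructing the output.** Fix $A$. For a shape $s$ at $\Gamma$, let $Y_{\Gamma,s}\subseteq L_\Gamma F_A$ consist of the elements of $F_A(\Gamma\times\Delta,Z)$ whose shapes lie over $s$ along $\pi_1$. These subfunctors are the components of $L_\Gamma F_A$.

We prove the following claim by induction on $B$, simultaneously for all $\Gamma$, $s$ and $\beta$.

*For every $\beta:Y_{\Gamma,s}\to F_B$, there is a term $t:\Gamma\times A[s]\to B$ such that, whenever $a|_\gamma$ has shape $s$,*

$$[\![t]\!](\gamma,\mathrm{rec}_\gamma(a))\big|_\delta=\beta(a|_{(\gamma,\delta)})\qquad\text{for all }\Delta\text{ and }\delta\in[\![\Delta]\!].\tag{8}$$

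The unit and products are immediate.

If $B=B_1+B_2$, then $\beta$ factors through one $F_{B_j}$, because $Y_{\Gamma,s}$ is connected. Compose the inductively given term with $\mathrm{in}_j$.

Suppose $B=x_i$. By Step 1, the functor $Z\mapsto Y_{\Gamma,s}(1,Z)$ is the representable functor $Z\mapsto\prod_jZ_j^{k_j}$. By the Yoneda lemma, $\beta$ at $\Delta=1$ is the projection onto a coordinate of sort $x_i$. Let $t$ return the corresponding field. This proves (8) for $\Delta=1$. The general case follows from (6) and naturality along $\Delta\to1$, which acts as the identity on $F_{x_i}$.

Finally, suppose $B=D^X$. By (4), $\beta$ corresponds to a map $\widetilde\beta:L_XY_{\Gamma,s}\to F_D$. Reassociating products gives

$$L_XY_{\Gamma,s}\cong\coprod_{s'\text{ over }s}Y_{\Gamma\times X,s'},$$

where "over" refers to the projection $\Gamma\times X\to\Gamma$. The induction hypothesis gives a term $t_{s'}$ for the restriction of $\widetilde\beta$ to each summand. The projection is an epimorphism by (C1), so (b) supplies an extension term $e$. Define

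$$t(\gamma,w)=\lambda\xi.\ \mathsf{case}\ e((\gamma,\xi),w)\ \mathsf{of}\ \{\mathrm{in}_{s'}w'\mapsto t_{s'}((\gamma,\xi),w')\}_{s'}.$$

Suppose $a|_\gamma$ has shape $s$, and let $g=[\![t]\!](\gamma,\mathrm{rec}_\gamma(a))$. By (b) and the induction hypothesis,

$$g(\xi)|_\delta=\widetilde\beta(a|_{(\gamma,\xi,\delta)})$$

for all $\xi$ and $\delta$. For each $\sigma:\Delta\to X$, equations (5) and (6) now give

$$(g|_\delta)_\sigma=g(\sigma\delta)|_\delta=\widetilde\beta(a|_{(\gamma,\sigma\delta,\delta)})=\beta(a|_{(\gamma,\delta)})_\sigma.$$

This proves (8), and hence the claim.

**Step 4: conclusion.** Take $\Gamma=1$ and identify $L_1F_A$ with $F_A$. The term $t_\alpha$ first applies (a). In branch $s$, it applies the term given by Step 3 for the restriction of $\alpha$ to $Y_{1,s}$. Equation (7) follows from (8). ∎

Let $\mathcal C^+$ be the category whose objects are the $\mathcal C$-types and whose morphisms $A\to B$ are the natural transformations $F_A\to F_B$.

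**Proposition 9.** *The category $\mathcal C^+$ is an argument category. If $A$ and $B$ are isomorphic in $\mathcal C^+$, then $A\cong B$.*

*Proof.* Hom-sets are finite by Lemma 4. The terminal object and products are computed pointwise.

To see that projections are epimorphisms, suppose $\alpha,\alpha':F_A\to F_D$ agree after composition with $F_A\times F_B\to F_A$. If every $Z_i$ is nonempty, then $F_B(\Gamma,Z)$ is nonempty, by induction on $B$. Hence $\alpha$ and $\alpha'$ agree at such $Z$.

For arbitrary $Z$, consider the inclusion $h:Z\to Z+\mathbf1$. The map $F_D(\mathrm{id},h)$ is injective, by induction on $D$. Naturality then shows that $\alpha$ and $\alpha'$ agree at $Z$. The other projection is treated in the same way, so (C1) holds.

By Lemma 7, equation (7) determines $[\![t_\alpha]\!]$ uniquely. It follows that $\alpha\mapsto[\![t_\alpha]\!]$ preserves identities, composition and projections. This proves (C2).

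If $\alpha$ is invertible, then $t_\alpha$ and $t_{\alpha^{-1}}$ therefore denote mutually inverse functions for every $Z$. By the finite model property, they are mutually inverse modulo βη. ∎

## 6. Proof of Theorem A

Let $\mathcal C_0$ have as objects the types built from $1$ by products, with exactly one morphism between any two objects. This is an argument category. Inductively, let $\mathcal C_{k+1}$ be the full subcategory of $\mathcal C_k^+$ on the monomial types. It contains $1$ and is closed under products, so it is an argument category by Proposition 9.

Every $\mathcal C_k$ satisfies the hypothesis of Proposition 6. This is clear for $\mathcal C_0$. For $\mathcal C_{k+1}$, it follows from the conclusion of Proposition 6 for $\mathcal C_k$.

The sets of objects of the $\mathcal C_k$ increase with $k$. Every normal type is a $\mathcal C_k$-type for all large $k$, by induction on the type. Indeed, if $B$ and $X$ are $\mathcal C_k$-types and $X$ is monomial, then $X\in\mathcal C_{k+1}$, so $B^X$ is a $\mathcal C_{k+1}$-type.

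Now suppose $|A|=|B|$. By Lemma 3, we may assume that $A$ and $B$ are normal. Choose $k$ so that both are $\mathcal C_k$-types. They are isomorphic in $\mathcal C_k^+$ by Proposition 6, and so $A\cong B$ by Proposition 9.

The converse follows by counting elements of finite sets. Decidability follows from Macintyre's theorem. When the types are isomorphic, enumerating pairs of terms and βη-derivations finds an isomorphism and its inverse. ∎

## 7. Computational effects

In this section, types are *isomorphic* if they are isomorphic in every model, under every interpretation of the atoms. Since the syntax forms a model, this is the same as definable isomorphism.

The translations below use the value atoms $x_i$, a fresh atom $r$, and, for CBPV, computation atoms $w_j$. Classify the generators over these atoms by recursion on stage. A generator is *odd* if it is some $w_j$, or is $r^\mu$ with $\mu$ a possibly empty product of even generators. All other generators are *even*. In particular, $r$ is odd and each $x_i$ is even.

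Each monomial factors uniquely into an odd part and an even part. Two consequences of the definition will be used.

- **(P1)** If $c$ is a polynomial in even generators with coefficients in $\mathbb N$, then $r^{c+1}$ is a nonempty product of odd generators.
- **(P2)** If a monomial $m$ has a nontrivial odd part, then $r^m$ is an even generator.

### The monadic metalanguage

Add a constructor $TA$ to the types of Section 1. A model is a bicartesian closed category with a strong monad [16]. Let $(-)^\circ$ fix atoms and commute with the old constructors, and put

$$(TA)^\circ=r^{\,r^{A^\circ+1}}.$$

*Proof of Theorem B(1).* For a finite set $r$, this formula defines a strong monad on finite sets, namely continuations with one exception. Hence isomorphic types have arithmetically equal translations.

Conversely, suppose $|A^\circ|=|B^\circ|$. We use induction on the maximum nesting depth of $T$ in $A$ and $B$. Depth zero is Theorem A.

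Let $c_1,\dots,c_l$ be the distinct functions $|C^\circ|$, as $TC$ ranges over the subexpressions of $A$ and $B$. For each $c_j$, choose such a $C_j$ of least depth. Number them in order of nondecreasing depth, and introduce fresh atoms $y_1,\dots,y_l$.

For a subexpression $D$, let $D'$ be obtained by replacing each maximal subexpression $TC$ by the $y_j$ for which $|C^\circ|=c_j$. Then $C_j'$ contains only those $y_i$ with $i<j$. By the induction hypothesis, $C\cong C_j$ for each replaced $TC$. Hence $D\cong D'[TC_j/y_j]_j$. By Theorem A, it suffices to prove $|A'|=|B'|$.

Let $\theta$ be the substitution of functions

$$y_j\mapsto r^{\,r^{c_j+1}}.$$

It satisfies $\theta|D'|=|D^\circ|$. We show that $\theta$ sends the generators occurring in $|A'|$ and $|B'|$ to distinct generators. The equality $|A'|=|B'|$ then follows from Lemma 1.

Say that a generator $p^m$ *depends on* the generators occurring in $p$ and $m$, and that $y_j$ depends on those occurring in $|C_j'|$. This relation is well founded: order generators first by the largest index of a $y$-atom used in their construction, and then by stage. Choose a finite list of distinct generators that includes those of $|A'|$ and $|B'|$, and in which each entry is preceded by all those on which it depends.

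We prove along this list that the images under $\theta$ are distinct even generators. On the polynomial ring generated by the earlier entries, $\theta$ is then an injective renaming of indeterminates. The next entry $g$ has one of three forms.

1. If $g=x_i$, then $\theta g=x_i$ is even.
2. Suppose $g=y_j^m$, where $m=1$ is allowed. Then $\theta g=r^{\,r^{c_j+1}\cdot\theta m}$. The function $c_j=\theta|C_j'|$ is a polynomial in even generators with coefficients in $\mathbb N$. By (P1), the exponent has nontrivial odd part $r^{c_j+1}$ and even part $\theta m$. By (P2), $\theta g$ is an even generator with base $r$. It determines $j$ and $\theta m$.
3. Otherwise $g=p^m$, with $m\neq1$ and $p$ a base other than the $y_j$. Then $\theta p$ is a base other than $r$. So $\theta g=(\theta p)^{\theta m}$ is an even generator, and it determines $\theta p$ and $\theta m$.

The three cases have disjoint images. Within each case, injectivity on the earlier polynomial ring shows that $\theta g$ differs from all earlier images. This completes the induction.

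Decidability again follows from Macintyre's theorem. ∎

### Call-by-push-value

We use the models of [5, 13]. The value types and computation types are

$$A::=x_i\mid0\mid1\mid A+A\mid A\times A\mid UB,\qquad B::=w_j\mid FA\mid A\to B\mid\top\mid B\mathbin{\&}B.$$

Isomorphism of computation types means isomorphism by stacks in the empty context.

The translation fixes atoms and commutes with $0,1,+,\times$. On the remaining constructors it is

$$(UB)^\circ=r^{B^\circ},\qquad(FA)^\circ=r^{A^\circ+1},\qquad(A\to B)^\circ=A^\circ\times B^\circ,$$

$$\top^\circ=0,\qquad(B\mathbin{\&}B')^\circ=B^\circ+B'^\circ.$$

Every exponentiation here has base $r$. So translations are analytic on positive arguments, and Hardy's theorem applies as before.

The axioms are the commutative semiring laws for value types, the commutative monoid laws for $(\&,\top)$, and

$$1\to B\cong B,\qquad (A\times A')\to B\cong A\to(A'\to B),$$

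$$0\to B\cong\top,\qquad (A+A')\to B\cong(A\to B)\mathbin{\&}(A'\to B),$$

$$A\to\top\cong\top,\qquad A\to(B\mathbin{\&}B')\cong(A\to B)\mathbin{\&}(A\to B'),$$

$$U\top\cong1,\qquad U(B\mathbin{\&}B')\cong UB\times UB'.$$

*Proof of Theorem B(2).* The axioms hold in every model, by the universal properties of products, powers and distributive coproducts, and because $U$ is a right adjoint.

Next, fix a nonempty finite set $r$ and consider the following model. Values are finite sets. Computation objects are finite sets equipped with a map to $r$. A morphism $B\to B'$ over $\Gamma$ is a function $\Gamma\times B'\to B$ commuting with the maps to $r$.

In this model, products of computation objects are disjoint unions, the power of $B$ by $A$ is $A\times B$, and coproducts of values are distributive. Put $UB=r^B$ and $FA=r^{A+1}$, where $FA\to r$ evaluates at the added point. Morphisms $FA\to B$ over $\Gamma$ correspond naturally to functions $\Gamma\times A\to r^B$, which gives the required adjunction. The cardinality of each type is the value of its translation. Hence isomorphic types have arithmetically equal translations.

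It remains to derive isomorphism from equality of translations using the axioms. They reduce every type to a normal form of the following kind.

- A value type is a finite sum of types $M$.
- Each $M$ is a finite product of atoms $x_i$ and types $UN$.
- A computation type is a finite $\&$-product of types $N$.
- Each $N$ is $M\to w_j$ or $M\to FA$, with $A$ in normal form.

A simultaneous induction, using (P1) and (P2), establishes three facts.

- Each $|M^\circ|$ is an even monomial.
- Each $|N^\circ|$ is a monomial with even part $|M^\circ|$ and nontrivial odd part $w_j$ or $r^{|A^\circ|+1}$.
- Each $|(UN)^\circ|=r^{|N^\circ|}$ is an even, non-atomic generator.

By Lemma 1, the value of the translation of a normal form determines its multiset of monomials. Each $|M^\circ|$ determines its multiset of generators, and so its atoms and the functions $|N^\circ|$ of its other factors. Each $|N^\circ|$ determines $|M^\circ|$, and also determines either $w_j$ or $|A^\circ|$.

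By induction on size, normal forms with arithmetically equal translations therefore agree up to reordering and rebracketing. They are equal by the axioms, and comparing normal forms decides isomorphism. ∎
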